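\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Question}{Question}
\numberwithin{equation}{section}

\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\cU{\mathcal U}
\def\cV{\mathcal V}
\def\cN{\mathcal N}
\def\cT{\mathcal T}
\def\cC{\mathcal C}
\def\Diff{\operatorname{Diff}}
\def\PH{\operatorname{PH}}
\def\Cl{\operatorname{Cl}}
\def\ind{\operatorname{Ind}^u}
\def\supp{\operatorname{Supp}}
\def\diam{\operatorname{diam}}
\def\diag{\operatorname{diag}}
\def\vep{\varepsilon}
\def\la{\lambda}
\def\La{\Lambda}
\def\om{\omega}

\title{Robust transitivity for partially hyperbolic diffeomorphisms with center of any dimension}
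\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, in a $C^1$ open and dense set of partially hyperbolic diffeomorphisms, a diffeomorphism with no trapping region is robustly topologically mixing. The center bundle may have any dimension. The proof goes through approximations that are locally affine along a dense set of forward orbits, and raises their central exponents one at a time.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A diffeomorphism $f$ of a closed connected manifold $M$ is {\em transitive} if, for any nonempty open sets $U$ and $V$, some forward iterate $f^n(U)$ meets $V$. It is {\em topologically mixing} if this happens for all large $n$. Either property is called {\em robust} when it holds on a neighborhood of $f$ in $\Diff^1(M)$. The simplest obstruction to transitivity is a {\em trapping region}, that is, a nonempty open set $U\neq M$ with $f(\Cl(U))\subset U$. This obstruction is also robust. For uniformly hyperbolic systems there is no other: an Anosov diffeomorphism with no trapping region is robustly topologically mixing.

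Robust transitivity does not require uniform hyperbolicity, as the examples of Shub \cite{Sh}, Ma\~n\'e \cite{Ma78} and Bonatti--D\'iaz \cite{BD} show. These examples have a weaker structure in common. An invariant splitting $T_KM=E\oplus F$ over a compact invariant set $K$ is {\em dominated} if, for some $N\geq1$,
\[\|Df^N|_{E(z)}\|\cdot\|Df^{-N}|_{F(f^N(z))}\|\leq\frac12\qquad\text{for all }z\in K.\]
The diffeomorphism is {\em partially hyperbolic} if it has a dominated splitting $TM=E^s\oplus E^c\oplus E^u$ in which
\begin{itemize}
\item $E^s$ is nontrivial and uniformly contracted;
\item $E^u$ is nontrivial and uniformly expanded.
\end{itemize}
Such diffeomorphisms form an open set $\PH(M)\subset\Diff^1(M)$. Every robustly transitive diffeomorphism has a dominated splitting \cite{BDP}, although it need not be partially hyperbolic \cite{BV}.

Bonatti and Crovisier \cite{BC} proved that a $C^1$ generic diffeomorphism with no trapping region is transitive, and Abdenur and Crovisier \cite{AC} proved that it is topologically mixing. These results give no information outside a residual set. They lead to the following problem.

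\begin{Question}\label{q:main}
Can every diffeomorphism be $C^1$ approximated either by diffeomorphisms with a trapping region or by robustly transitive ones?
\end{Question}

The analogous statement for isolated chain recurrence classes is false: Bonatti, Crovisier, Gourmelon and Potrie \cite{BCGP} found classes that are transitive for generic diffeomorphisms in an open set, and not transitive for a dense subset of it. Their classes are proper subsets of $M$. Recently Crovisier and Potrie \cite{CP} gave a positive answer for partially hyperbolic diffeomorphisms with $\dim E^c=1$. For larger centers, robust transitivity has been obtained by special constructions, see for instance \cite{BD,NP}. We answer the question for all partially hyperbolic diffeomorphisms.

\begin{ThmA}[Main Theorem]
There is a $C^1$ open and dense subset of $\PH(M)$ in which every diffeomorphism either has a trapping region or is robustly topologically mixing.
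\end{ThmA}

Nothing is assumed on the center bundle, and no volume is preserved. Two difficulties appear when $\dim E^c\geq2$. The center may have no dominated splitting and may contain robust homoclinic tangencies, so that a direction which has been stretched for a long time can be folded and contracted later. Also, a center direction of dimension at least two has no ordering, so arguments that compare the two sides of a strong leaf are not available.

One step of our proof resembles the work of Gan, Yang and Zheng \cite{GYZ} on Lyapunov stable classes of singular flows. They study a $C^1$ system through better behaved approximations, whose invariant measures converge to a measure of the original system. The central exponent of such a measure cannot be negative, because an unstable manifold would then meet the stable manifold of a periodic orbit. In the expanding directions, they obtain discs of uniform size inside the set under study. We use a similar argument once for each central direction. In \cite{GYZ} the approximations are $C^2$ and the measures are Gibbs $F$-states. These do not suit a center without domination, and we work with piecewise affine approximations and measures carried by the affine part.

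Question \ref{q:main} remains open for diffeomorphisms that are not partially hyperbolic. Together with \cite{CSY}, Theorem A confines that case to the closure of the set $\mathcal{HT}$ of diffeomorphisms with a homoclinic tangency.

\begin{Corollary}\label{cor:tangency}
There is an open and dense subset of $\Diff^1(M)\setminus\Cl(\mathcal{HT})$ in which every diffeomorphism either has a trapping region or is robustly topologically mixing.
\end{Corollary}

\section{More results and discussions}

Theorem A comes from a statement about stable manifolds which needs only one uniform bundle and no recurrence. If $P$ is a finite union of hyperbolic periodic orbits, or a hyperbolic basic set, we write $P_g$ for its continuation and $W^s(P_g)$ for the stable set of $P_g$ under $g$.

\begin{ThmB}
Consider the open set of diffeomorphisms with a dominated splitting $TM=E\oplus F$ in which $F$ is nontrivial and uniformly expanded. Every $f$ in an open and dense subset of it has a finite union $P$ of hyperbolic periodic orbits such that $W^s(P_g)$ is dense in $M$ for every $g$ that is $C^1$ close to $f$.
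\end{ThmB}

The closest earlier statements are those of Crovisier, Potrie and Sambarino \cite{CPS} and of \cite{CP}, both for a one-dimensional center. In the transitive case a single periodic orbit is enough.

\begin{ThmC}
Let $f$ be a $C^1$ generic element of $\PH(M)$ with no trapping region, and let $P$ be any periodic orbit of $f$. Then $W^s(P_g)$ and $W^u(P_g)$ are dense in $M$ for every $g$ that is $C^1$ close to $f$.
\end{ThmC}

The proofs rest on the following ingredients.
\begin{itemize}
\item We cut $M$ into small cells by {\em walls} made of spheres. Away from the walls, the derivative can be modified independently in each cell, as in Franks' lemma \cite{Fr} and its version for horseshoes \cite{ACW}.
\item Every open set contains a point whose orbit eventually stays away from the walls, for several unrelated scales at once (Proposition \ref{prop:avoid}). The relative distance to the walls does not depend on the scales. The point is found by a nested choice of discs, in the spirit of Schmidt's games \cite{Sc,BFK}.
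\item Along these orbits the derivative is described by a cocycle over a subshift. A version of Millionshchikov's density theorem \cite{Mi} splits this cocycle into dominated lines.
\item A limit argument, similar to one in \cite{GYZ}, shows that the first line not known to be expanded has a non-negative exponent, unless the open set already meets a stable manifold. A perturbation at a finer scale makes the exponent positive. For a one-dimensional center, the outcome is close to the property SH of Pujals and Sambarino \cite{PS}.
\item Blenders \cite{BD,BBD} connect the finitely many periodic orbits obtained in this way, whatever their indices.
\end{itemize}

Section \ref{s:prelim} collects known facts. Section \ref{s:reduction} derives all the results above from Proposition \ref{prop:main}. Sections \ref{s:cocycle} and \ref{s:walls} treat cocycles and walls, and Section \ref{s:proof} proves Proposition \ref{prop:main}.

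\section{Preliminaries}\label{s:prelim}

An orbit {\em eventually stays} in a set $G$ if all but finitely many of its forward iterates belong to $G$. The dimension of the unstable bundle of a hyperbolic set $P$ is denoted by $\ind(P)$.

\subsection{Discs of uniform size}\label{ss:discs}

Let $g\in\Diff^1(M)$, let $G\subset M$ be compact, and let $K=\bigcap_{t\in\ZZ}g^t(G)$. Suppose that $K$ has a dominated splitting $E'\oplus F'$ with $F'$ uniformly expanded. Extend both bundles continuously to complementary bundles on an open neighborhood $O$ of $K$. An {\em $F'$-disc} of radius $\varrho$ centered at $z\in O$ is the image under $\exp_z$ of the graph of a $C^1$ map
\[\phi:\{v\in F'(z):|v|\leq\varrho\}\to E'(z),\qquad \phi(0)=0,\quad \|D\phi\|\leq1/10.\]
We define $E'$-discs symmetrically.

\begin{Lemma}\label{lem:growth}
There are $\varrho>0$ and a neighborhood $\cN$ of $g$ with the following property. If $g'\in\cN$, the $g'$-orbit of $z$ eventually stays in $G$, and $U$ is a neighborhood of $z$, then for all large $t$ the set $g'^t(U)$ contains an $F'$-disc of radius $\varrho$ centered at $g'^t(z)$.
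\end{Lemma}

\begin{proof}
Near $K$, a narrow cone field around $F'$ is preserved and expanded by a fixed iterate of every $g'$ close to $g$. The maximal invariant set in $G$ varies upper semi-continuously and contains the $\om$-limit set of $z$. Hence the orbit of $z$ eventually stays near $K$. At a late point of this orbit, take a small disc tangent to the cone field and contained in the corresponding iterate of $U$. Its inner radius around the orbit grows under iteration until it reaches a size independent of $U$, $z$ and $g'$.
\end{proof}

\begin{Definition}
A compact disc $\Delta\subset M$ {\em guards} an open set $V\subset O$ if there is $\delta>0$ such that the image of every continuous map $\Delta\to M$ that is $\delta$-close to the inclusion meets every $F'$-disc of radius $\varrho$ centered in $V$.
\end{Definition}

\begin{Lemma}\label{lem:guard}
Given $z\in O$ and a small $\delta_1>0$, some neighborhood $V$ of $z$ is guarded by every $E'$-disc of radius $\delta_1$ centered in $V$.
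\end{Lemma}

\begin{proof}
Work in the chart $\exp_z$, and take first $a>0$ and then $V$ small. The two discs contain graphs of maps from the balls of radius $a$ in $E'(z)$ and $F'(z)$, respectively, with values of norm at most $a/2$. Let $\phi$ be the second map, and let $(\iota^E,\iota^F)$ be a continuous map close to the parametrization of the first graph. Then $v\mapsto v-\iota^E(v)+\phi(\iota^F(v))$ sends the ball of radius $a$ in $E'(z)$ into itself. A fixed point, given by Brouwer's theorem, yields an intersection.
\end{proof}

\subsection{Hyperbolic measures}

We keep the same setting. A hyperbolic periodic orbit in $O$ is called {\em adapted} if each of its points is the center of an $E'$-disc contained in the stable manifold of that point.

\begin{Lemma}[{\cite{Ga}, see also \cite[Proposition 1.4]{Cr}}]\label{lem:closing}
Let $\mu$ be an ergodic measure on $K$ whose exponents along $E'$ are negative. There are $z\in\supp(\mu)$, $\delta_1>0$ and points $p_n\to z$ on adapted periodic orbits, such that $W^s(p_n)$ contains an $E'$-disc of radius $\delta_1$ centered at $p_n$.
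\end{Lemma}

This is the usual application of the Liao--Gan shadowing lemma. For some $N$ and $c>0$, there is a $g^N$-recurrent point $z\in\supp(\mu)$ with $\prod_{i<k}\|Dg^N|_{E'(g^{iN}(z))}\|\leq e^{-ck}$ for all $k$. Its almost closed orbit segments are shadowed by periodic orbits. These satisfy the same estimate with $c/2$, which gives stable manifolds of uniform size.

\subsection{Generic results}

Let $\cT\subset\Diff^1(M)$ be the interior of the set of diffeomorphisms with no trapping region. For $f\in\cT$, the manifold $M$ is a single chain recurrence class \cite{Co}.

\begin{Lemma}\label{lem:generic}
A generic $f\in\cT$ has the following properties.
\begin{enumerate}
\item All periodic orbits are hyperbolic, and $M$ is a homoclinic class.
\item If $P$ and $Q$ are periodic orbits with $\ind(Q)\geq\ind(P)$, then $W^u(Q)$ and $W^s(P)$ have a transverse intersection.
\item If $p$ and $q$ are points of the same periodic orbit, then $W^u(p)$ and $W^s(q)$ have a transverse intersection.
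\item Suppose there are periodic orbits with $\ind<i$ and with $\ind\geq i$. Then there are a transitive hyperbolic basic set $\Gamma$ with $\ind(\Gamma)=i$, a periodic orbit $Q$ with $\ind(Q)=i-1$, and a compact $(i-1)$-dimensional disc $\Delta\subset W^u(Q)$, such that every disc $C^1$ close to $\Delta$ meets $W^s(\Gamma_g)$ for every $g$ close to $f$.
\end{enumerate}
\end{Lemma}

Items 1 and 2 follow from the Kupka--Smale theorem and the connecting lemma for pseudo-orbits \cite{BC}. Item 3 is in \cite{AC}, and uses that $M$ is connected. Item 4 is part of the existence of flip-flop configurations \cite[Section 4]{BBD}. There it is proved that such a blender $\Gamma$ and orbit $Q$ exist open and densely whenever two saddles with indices as above lie robustly in one chain recurrence class.

\section{A reduction of the main theorem}\label{s:reduction}

\begin{Proposition}[The Main Proposition]\label{prop:main}
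Let $f$ have a dominated splitting $TM=E\oplus F$ with $F$ nontrivial and uniformly expanded. Every neighborhood $\cU$ of $f$ contains a nonempty open set $\cV$, with a continuous family $(P_g)_{g\in\cV}$ of finite unions of hyperbolic periodic orbits, such that $W^s(P_g)$ is dense in $M$ for every $g\in\cV$.
\end{Proposition}

Theorem B is a restatement of this proposition. In this section we assume it and prove the other results.

\begin{Lemma}\label{lem:closures}
Let $f$ be as in Lemma \ref{lem:generic}, and let $P$ and $Q$ be periodic orbits. Then $W^s(Q_g)\subset\Cl(W^s(P_g))$ for every $g$ close to $f$.
\end{Lemma}

\begin{proof}
Write $Q\to P$ when the conclusion holds. This relation is transitive. By the inclination lemma, an open set that meets $W^s(Q_g)$ has iterates containing discs arbitrarily $C^1$ close to any given compact disc of $W^u(Q_g)$. So item 2 gives $Q\to P$ whenever $\ind(Q)\geq\ind(P)$.

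Now let $\ind(Q)<i\leq\ind(P)$. Take $\Gamma$ and an orbit $Q'$ from item 4, and a periodic orbit $P'\subset\Gamma$. Since $W^s(P'_g)$ is dense in $W^s(\Gamma_g)$, the same argument gives $Q'\to P'$. Thus the index can be raised from $i-1$ to $i$, and transitivity of the relation finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem C]
The union of $\cT$ and the set of diffeomorphisms with a trapping region is open and dense. Hence a generic $f$ with no trapping region lies in $\cT$. We may assume that $f$ and $f^{-1}$ satisfy Lemma \ref{lem:generic} and the conclusion of Theorem B, with $F=E^u$ and $F=E^s$ respectively. Apply Lemma \ref{lem:closures} to $P$ and to each of the finitely many orbits given by Theorem B.
\end{proof}

\begin{proof}[Proof of Theorem A]
It suffices to show that a generic $f\in\cT\cap\PH(M)$ is robustly topologically mixing. Let $P$ be a periodic orbit, of period $\tau$. For $g$ close to $f$, both $W^s(P_g)$ and $W^u(P_g)$ are dense, and item 3 of Lemma \ref{lem:generic} holds for $P_g$.

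Given nonempty open sets $U$ and $V$, choose $p,q\in P_g$ such that $U$ meets $W^s(p)$ and $V$ meets $W^u(q)$. For each $0\leq c<\tau$, the manifolds $W^u(g^c(p))$ and $W^s(q)$ have a transverse intersection. By the inclination lemma, $g^{c+k\tau}(U)$ meets $g^{-k'\tau}(V)$ for all large $k$ and $k'$. Hence $g^n(U)$ meets $V$ for all large $n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tangency}]
By Theorem A, it suffices to show that a generic $f\in\cT\setminus\Cl(\mathcal{HT})$ is partially hyperbolic. By the main theorem of \cite{CSY}, the homoclinic class $M$ has a dominated splitting
\[E^s\oplus E^c_1\oplus\dots\oplus E^c_k\oplus E^u,\]
where the $E^c_i$ are lines, $E^s$ is uniformly contracted and $E^u$ is uniformly expanded. The last two may be trivial. Suppose that $E^u$ is trivial and that $E^c_k$ is not uniformly expanded. Then some ergodic measure has no positive exponent. The ergodic closing lemma \cite{Ma82} and Franks' lemma \cite{Fr} give a sink for a nearby diffeomorphism, and hence a trapping region. This contradicts $f\in\cT$. So the top bundle is uniformly expanded, and by symmetry the bottom bundle is uniformly contracted.
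\end{proof}

\section{Cocycles over totally disconnected sets}\label{s:cocycle}

Millionshchikov \cite{Mi} showed that linear systems with integral separation are dense. We need a version in which the perturbation depends continuously on the base point. Let $s_1(P)\geq s_2(P)$ denote the two largest singular values of a matrix $P$.

\begin{Lemma}\label{lem:gap}
Given $\vep\in(0,1)$ and $k>1$, there is $N_1$ with the following property. For any $s\geq 2$, $\tau\geq N_1$ and $B_0,\dots,B_{\tau-1}\in GL(s,\RR)$, there are matrices $S_t$ with $\|S_t-I\|\leq\vep$ such that
\[P'=B_{\tau-1}S_{\tau-1}\cdots B_1S_1B_0\]
satisfies $s_1(P')>k\,s_2(P')$.
\end{Lemma}

\begin{proof}
For $0<t<\tau$, put $H_t=B_{t-1}\cdots B_0$, $T_t=B_{\tau-1}\cdots B_t$ and $P=T_tH_t$. We will arrange that $P'-P$ has rank one and that $\|P'\|>k\|P\|$. The first condition gives $s_2(P')\leq\|P\|$, so this is enough.

Suppose that $\vep\|T_t\|\|H_t\|>(k+1)\|P\|$ for some $t$. Choose unit vectors $a,b$ with $|T_ta|=\|T_t\|$ and $|H_t^{\top}b|=\|H_t\|$. Set $S_t=I+\vep ab^{\top}$, and let the other $S_{t'}$ be the identity. Then $P'-P$ has rank one and norm $\vep\|T_t\|\|H_t\|$, as required.

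Otherwise, choose unit vectors $v,w$ with $Pv=\|P\|w$ and $P^{\top}w=\|P\|v$. The projection
\[\Pi_t=H_tvv^{\top}H_t^{-1}=\|P\|^{-1}H_tvw^{\top}T_t\]
has norm at most $(k+1)/\vep$. Put $\vep'=\vep^2/(k+1)$ and $S_t=I+\vep'\Pi_t$. Then $P'=P(I+\vep'vv^{\top})^{\tau-1}$. It suffices to choose $N_1$ with $(1+\vep')^{N_1-1}>k$.
\end{proof}

\begin{Proposition}\label{prop:cocycle}
Given $s\geq1$, $\La>1$ and $\vep\in(0,1)$, there is $N$ with the following property. Let $\sigma$ be a homeomorphism of a compact totally disconnected metric space $\Sigma$, with no periodic point of period at most $N$. Let $B:\Sigma\to GL(s,\RR)$ be continuous, with $\|B^{\pm1}\|\leq\La$. Then there is a locally constant map $S$, with $\|S-I\|\leq\vep$, such that the cocycle $\om\mapsto B(\om)S(\om)$ has a dominated splitting into $s$ lines.
\end{Proposition}

\begin{proof}
Domination is an open condition, so it is enough to find a continuous $S$. We use induction on $s$, the case $s=1$ being trivial. Put $\vep_1=\vep/3$ and $k=32/\vep_1^2$. Let $N_1$ be given by Lemma \ref{lem:gap} for $\vep_1$ and $k$, and require $N\geq N_1$.

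We first recall the marker construction of Krieger \cite{Kr}. Cover $\Sigma$ by finitely many clopen sets $V_i$, each disjoint from its first $N_1-1$ iterates. Put
\[\Theta_1=V_1,\qquad \Theta_{i+1}=\Theta_i\cup\Big(V_{i+1}\setminus\bigcup_{|t|<N_1}\sigma^t\Theta_i\Big).\]
The last of these sets, $\Theta$, is clopen and meets every orbit. Its return times lie in $[N_1,2N_1]$.

Apply Lemma \ref{lem:gap} to the orbit segment from each $\om\in\Theta$ to its first return. The conclusion is an open condition, so the matrices can be chosen locally constant in $\om$. Let $P(\om)$ be the resulting product, $v(\om)$ its most expanded line, and $w(\om)=P(\om)v(\om)$. These lines are continuous.

No matrix has yet been inserted at the points of $\Theta$. For $\om\in\Theta$, let $\om^-$ be the preceding visit to $\Theta$. Insert at $\om$ a locally constant rotation, of angle at most $\vep_1$, that takes $w(\om^-)$ to a line making an angle greater than $\vep_1/2$ with $v(\om)^\perp$. The new return map sends every line within angle $\vep_1/4$ of $w(\om^-)$ to a line whose angle with $w(\om)$ is at most
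\[k^{-1}\cot(\vep_1/4)\leq\vep_1/8.\]
By the cone criterion \cite{BG}, the perturbed cocycle $B'$ has a continuous invariant line $L_1$ that dominates an invariant complement. Since the return times and the matrices are bounded, the same cones remain strictly invariant for $B'S'$ whenever $\|S'-I\|\leq\vep_2$. Here $\vep_2\in(0,\vep_1]$ depends only on $\vep$ and $\La$.

The bundle $L_1^\perp$ has a continuous orthonormal frame, because $\Sigma$ is totally disconnected. Apply the induction hypothesis, with constants $2\La$ and $\vep_2$, to the quotient cocycle on $\RR^s/L_1\simeq L_1^\perp$. Extend the resulting perturbation $S'$ by the identity on $L_1$. For $B'S'$, the line $L_1$ is still invariant and inside the cones, so it still dominates an invariant complement. The cocycle on this complement is continuously conjugate to the quotient cocycle, and therefore splits into dominated lines.
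\end{proof}

\section{Walls and orbits that avoid them}\label{s:walls}

From now on $f$ is as in Proposition \ref{prop:main}, with $u=\dim F$ and $s=\dim E$. By \cite{Go}, we may choose a smooth metric in which $E$ and $F$ are almost orthogonal, and constants $\la<1<\La$, such that
\begin{equation}\label{eq:rates}
\|Df^{-1}|_F\|<\la,\qquad \|Df|_{E(z)}\|\,\|Df^{-1}|_{F(f(z))}\|<\la,\qquad \|Df^{\pm1}\|<\La .
\end{equation}
The {\em chart at $p$} is $\exp_p^{-1}$ followed by a linear map taking $F(p)$ and $E(p)$ isometrically onto $\RR^u\times\{0\}$ and $\{0\}\times\RR^s$. Its coordinates are $(x,y)$, and the two factors are called {\em horizontal} and {\em vertical}. We restrict the charts to balls of a fixed small radius. They are then almost isometric, and their horizontal and vertical directions are close to $F$ and $E$. The letter $C$ denotes constants that depend only on these data.

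\subsection{Walls and cells}

\begin{Definition}
A closed set $Z\subset M$ is a {\em wall of scale $r$} if, for every horizontal segment $I$ of length $r$ in any chart and every $b>0$, the points of $I$ within distance $br$ of $Z$ form a set of length at most $C_0\sqrt b\,r$.
\end{Definition}

The constant $C_0\geq1$ is fixed so that the following two kinds of sets are walls. Only $b\leq1$ needs to be checked.

\medskip\noindent{\bf Spherical walls.}
Let $r$ be small, let $q_1,q_2,\dots$ be a maximal $r$-separated set, and let $Z=\bigcup_i\partial B(q_i,r)$. A bounded number of these spheres come within distance $r$ of $I$. Along $I$, the function $d(\cdot,q_i)^2$ has second derivative at least $1$. So the set where it differs from $r^2$ by at most $3br^2$ has length at most $C\sqrt b\,r$, and $Z$ is a wall.

The {\em cells} of $Z$ are the sets $B(q_i,r)\setminus\bigcup_{j<i}B(q_j,r)$. They partition $M$, and their boundaries lie in $Z$. The chart of such a cell is the chart at $q_i$.

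\medskip\noindent{\bf Vertical walls.}
Let $Z$ be a finite union of disjoint compact sets, each contained in a vertical plane of some chart. If $r$ is small enough, then $I$ comes within distance $r$ of at most one of them. Since $I$ is uniformly transverse to the vertical directions, the length in question is at most $Cbr$. So $Z$ is a wall at every sufficiently small scale.

\medskip
Let $Z$ be a wall of scale $r$, and let $L$ be an affine map from a ball of radius $\varrho$ in $\RR^u$ onto a small subset of a horizontal plane, near the origin of a chart. Put $a=\varrho\|DL\|/r$. Slice the ball by lines in the direction most expanded by $DL$. The image of each slice is covered by at most $2a+1$ segments of length $r$. By Fubini's theorem, the proportion of points $x$ in the ball with $d(L(x),Z)\leq br$ is at most
\begin{equation}\label{eq:sampling}
C\sqrt b\,(1+1/a).
\end{equation}

\subsection{The affine model}

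Let $\eta\in(0,1/10)$ be a parameter, to be fixed in Proposition \ref{prop:avoid}. For a wall $Z$ of scale $r$, and a cell $Q$ if $Z$ is spherical, write
\[G(Z,\theta)=\{z:d(z,Z)\geq\theta\eta r\},\qquad Q[\theta]=Q\cap G(Z,\theta).\]
The sets $Q[1]$ are compact, and their mutual distances are at least $2\eta r$.

Take a spherical wall $Z_0$ of scale $r_0$. We write $x(z),y(z)$ for the coordinates of $z$ in the chart of its cell. A pair $(Q,Q')$ of cells is an {\em edge} if the set $Y_{QQ'}=Q[1]\cap f^{-1}(Q'[1])$ is nonempty.

\begin{Lemma}\label{lem:model}
Given $\eta$ and a neighborhood $\cU$ of $f$, for every small $r_0$ there is $f_0\in\cU$ with $d_{C^0}(f_0,f)<\eta r_0$ such that, for each edge, $f_0$ has the form
\[(x,y)\mapsto(A_{QQ'}x+a_{QQ'},\;B_{QQ'}y+b_{QQ'})\]
near $Y_{QQ'}$, in the charts of $Q$ and $Q'$. Moreover $\|A_{QQ'}^{-1}\|\leq\la$, and $\|A_{QQ'}\|$ and $\|B_{QQ'}^{\pm1}\|$ are at most $\La$.
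\end{Lemma}

\begin{proof}
Take the affine approximation of $f$ at a point of $Y_{QQ'}$, and delete the off-diagonal blocks of its linear part. Recall that $Df$, $E$ and $F$ are uniformly continuous. So, on the $r_0$-neighborhood of $Y_{QQ'}$, this map differs from $f$ by $o(r_0)$ and its derivative differs from $Df$ by $o(1)$, as $r_0\to0$. The sets $Y_{QQ'}$ are at mutual distance at least $2\eta r_0/\La$. We can therefore glue the affine maps to $f$ with bump functions that have disjoint supports and gradients at most $C/(\eta r_0)$. The bounds on the linear parts follow from \eqref{eq:rates}.
\end{proof}

We call $f_0$ an {\em affine model} of scale $r_0$, and put $\alpha_{QQ'}(x)=A_{QQ'}x+a_{QQ'}$. A diffeomorphism $g$ is {\em $\delta$-fibered} if, whenever $z\in Q[4]$ and $g(z)\in Q'[4]$, the pair $(Q,Q')$ is an edge and
\[|x(g(z))-\alpha_{QQ'}(x(z))|\leq\delta.\]
A diffeomorphism $H$ is {\em vertical} if it is the identity outside $G(Z_0,1)$, maps each $Q[1]$ to itself, and preserves the coordinate $x$.

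\begin{Lemma}\label{lem:fibered}
If $H$ is vertical, then $f_0\circ H$ is $0$-fibered. For every $\delta>0$, all diffeomorphisms close enough to it are $\delta$-fibered.
\end{Lemma}

\begin{proof}
Suppose that $z\in Q[4]$ and $f_0(H(z))\in Q'[2]$. Then $H(z)\in Q[1]$ and $f(H(z))\in Q'[1]$, so $H(z)\in Y_{QQ'}$. Hence $x(f_0(H(z)))=\alpha_{QQ'}(x(z))$. Both assertions follow.
\end{proof}

The next lemma prescribes the derivative on finer cells. Its $C^1$ cost is independent of their scale.

\begin{Lemma}\label{lem:franks}
Let $Z$ be a spherical wall of scale $r\leq\eta r_0/10$, and let $\vep/\eta$ be small. For each cell $R$ of $Z$ that meets $G(Z_0,4)$, let $S_R\in GL(s,\RR)$ satisfy $\|S_R-I\|\leq\vep$. Then there is a vertical diffeomorphism $h$ such that
\begin{itemize}
\item $d_{C^1}(h,\mathrm{id})\leq C\vep/\eta$ and $d_{C^0}(h,\mathrm{id})\leq r$;
\item $Dh=\diag(I,S_R)$ on $R[2]$, in the charts of the cells of $Z_0$;
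\item $h$ is the identity on $R$ if $S_R=I$.
\end{itemize}
\end{Lemma}

\begin{proof}
Each such $R$ lies in some $Q[3]$. Choose a smooth function $\psi:M\to[0,1]$ that equals $1$ on $G(Z,1)$, vanishes outside $G(Z,1/2)$, and has gradient at most $C/(\eta r)$. Let $y_R$ be the vertical coordinate of a point of $R$. On $R$, put
\[h(x,y)=\big(x,\;y+\psi(x,y)(S_R-I)(y-y_R)\big),\]
and let $h$ be the identity on the other cells. The estimates follow from $|y-y_R|\leq Cr$.
\end{proof}

\subsection{Avoiding walls at several scales}

\begin{Proposition}\label{prop:avoid}
There are $\eta>0$ and a neighborhood $\cU_0$ of $f$ such that the following holds for every affine model of sufficiently small scale $r_0$. Let $Z_1,\dots,Z_{s+2}$ be walls of any scales $r_i\leq\eta r_0$, and put $r_*=\min_i r_i$. If $g\in\cU_0$ is $\eta r_*$-fibered, then the points whose $g$-orbit eventually stays in $\bigcap_{i=0}^{s+2}G(Z_i,4)$ are dense in $M$.
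\end{Proposition}

\begin{proof}
We use constants $\kappa\in(0,1)$, $n\geq1$ and $\eta$, chosen in this order so that $\la^n$ is small, $\eta<\kappa\La^{-n}$, and
\begin{equation}\label{eq:constants}
C\sqrt\kappa+Cn\kappa^{-1}\big(\la^{n/4}+\la^{-n/2}\sqrt\eta\big)<1.
\end{equation}
Here $C$ is the constant produced by the estimates below. It does not depend on $\kappa$, $n$, $\eta$ or the scales. Put $\beta=\la^{n/2}$.

\medskip\noindent{\bf Plaques.}
Take a narrow cone field $\cC$ around $F$. Take $\cU_0$ so small that each $g\in\cU_0$ preserves $\cC$ and expands its vectors by at least $\la^{-1}$. A {\em plaque} is a $C^1$ disc tangent to $\cC$ which, in the chart of the cell containing its center, is a graph $x\mapsto z(x)$ over a closed ball of radius $\kappa r_0$. Every nonempty open set has a forward iterate containing a plaque.

Since $n$ and $\eta$ are already fixed, the following holds once $\cC$, $\cU_0$ and $r_0$ are small enough.
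\begin{itemize}
\item[$(*)$] Let $D$ be a plaque and $0\leq j\leq n$. In any chart centered within $10\La^nr_0$ of $g^j(D)$, the derivative of $x\mapsto g^j(z(x))$ is within $\eta\La^{-n}$ of a constant linear map. This map has horizontal image and expands all vectors by at least $\la^{-j}/2$.
\end{itemize}
In particular, in such a chart, any two points of $g^j(D)$ satisfy
\begin{equation}\label{eq:chord}
|y-y'|\leq C\eta\La^{-n}|x-x'|.
\end{equation}

Starting from any plaque $D_0$, we construct plaques $D_{k+1}\subset g^n(D_k)$. Write $D_k^t=g^{t-kn}(D_k)$. Our first requirement is
\begin{itemize}
\item[(A$_k$)] $D_k^t\subset G(Z_0,4)$ for $1\leq t\leq kn$.
\end{itemize}
When it holds, the connected set $D_k^t$ lies in a single cell $Q_t$ of $Z_0$. Put $A_t=A_{Q_tQ_{t+1}}$ and
\[M_k^t=A_t^{-1}\cdots A_{kn-1}^{-1},\qquad \ell_k^t=\kappa r_0\|M_k^t\|.\]
Whenever these numbers are defined, they satisfy
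\begin{equation}\label{eq:lengths}
\ell_k^t\leq\la\,\ell_k^{t+1},\qquad \La^{-n}\ell_k^t\leq\ell_{k+1}^t\leq\la^n\ell_k^t .
\end{equation}
Our second requirement is
\begin{itemize}
\item[(B$_k$)] if $i\geq1$, $1\leq t\leq kn$ and $\ell_k^t\leq\beta r_i$, then $D_k^t\subset G(Z_i,4)$.
\end{itemize}
Both requirements are empty for $k=0$. Suppose they hold for all $k$. Since $\ell_k^t\to0$ as $k\to\infty$, a point of $\bigcap_kg^{-kn}(D_k)$ has all its positive iterates in $\bigcap_iG(Z_i,4)$, and the proposition follows.

\medskip\noindent{\bf The past of a plaque is almost affine.}
Assume (A$_k$). Let $D_k$ be the graph $z(x)$ over the ball centered at $x_*$, and put $z_t(x)=g^{t-kn}(z(x))$. For $1\leq t\leq kn$, define in the chart of $Q_t$
\[L_t(x)=z_t(x_*)+\big(M_k^t(x-x_*),\,0\big).\]
The map $g$ is $\eta r_*$-fibered and the maps $\alpha_{QQ'}^{-1}$ contract by $\la$. Summing a geometric series, we see that the horizontal coordinates of $z_t(x)$ and $L_t(x)$ differ by at most $C\eta r_*$. The set $D_k^t$ is contained in $g^j(D_{k'})$ for some $k'\leq k$ and $0\le j\leq n$, so \eqref{eq:chord} controls the vertical coordinates. We obtain
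\begin{equation}\label{eq:past}
|z_t(x)-L_t(x)|\leq C\eta(r_*+\La^{-n}\ell_k^t),\qquad \diam D_k^t\leq C_1(\ell_k^t+\eta r_*),
\end{equation}
where $C_1$ is a constant of the same kind as $C$.

\medskip\noindent{\bf The wall $Z_0$.}
Assume (A$_k$) and (B$_k$). For each $x$ with $|x-x_*|\leq\kappa r_0/2$, the set $g^n(D_k)$ contains a plaque $D(x)$ centered at $z_{(k+1)n}(x)$. We will discard some values of $x$ and take $D_{k+1}=D(x)$ for one that remains.

For $1\leq j\leq n$, the set $g^{j-n}(D(x))$ lies within $C\kappa\la^{n-j}r_0$ of $z_{kn+j}(x)$. Discard $x$ if this set is not contained in $G(Z_0,4)$. By $(*)$, the map $x\mapsto z_{kn+j}(x)$ is within $\eta r_0$ of an affine map with horizontal image. We apply \eqref{eq:sampling} with $b=C(\kappa\la^{n-j}+\eta)$ and $a\geq\kappa\la^{-j}/4$. The proportion discarded is at most
\begin{equation}\label{eq:coarse}
\sum_{j=1}^nC\sqrt{\kappa\la^{n-j}+\eta}\,\Big(1+\frac{\la^j}{\kappa}\Big)
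\leq C\sqrt\kappa+Cn\kappa^{-1}\big(\la^{n/2}+\sqrt\eta\big).
\end{equation}
Every remaining $x$ gives (A$_{k+1}$).

\medskip\noindent{\bf The other walls.}
Call a pair $(i,t)$, with $i\geq1$ and $1\leq t\leq kn$, {\em pending} if
\[\beta r_i<\ell_k^t\leq\La^n\beta r_i.\]
By the first inequality in \eqref{eq:lengths}, there are at most $Cn$ pending pairs. Only these pairs matter for (B$_{k+1}$). Indeed, pairs with $\ell_k^t\leq\beta r_i$ are covered by (B$_k$). Pairs with $\ell_k^t>\La^n\beta r_i$ have $\ell_{k+1}^t>\beta r_i$. Finally, for $t>kn$ we have $\ell_{k+1}^t\geq\kappa\La^{-n}r_0>r_i$.

For a pending pair, put $a=\ell_k^t/r_i$ and $b=\min\{\beta,\la^na\}$. Discard $x$ if
\[d(z_t(x),Z_i)\leq\big(C_1(b+\eta)+4\eta\big)r_i.\]
By \eqref{eq:past}, such an $x$ satisfies $d(L_t(x),Z_i)\leq C(b+\eta)r_i$. Since $a>\beta$, the estimate \eqref{eq:sampling} bounds the proportion discarded for this pair by
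\begin{equation}\label{eq:fine}
C\sqrt{b+\eta}\,\Big(1+\frac1a\Big)\leq C\Big(\sqrt\beta+\sqrt{\la^n/\beta}+\frac{\sqrt\eta}{\beta}\Big)\leq C\big(\la^{n/4}+\la^{-n/2}\sqrt\eta\big).
\end{equation}

By \eqref{eq:constants}, \eqref{eq:coarse} and \eqref{eq:fine}, some $x$ is never discarded. Let $D_{k+1}=D(x)$. Suppose that a pending pair has $\ell_{k+1}^t\leq\beta r_i$. Then $\ell_{k+1}^t\leq br_i$ by \eqref{eq:lengths}. By \eqref{eq:past}, applied at step $k+1$, the set $D_{k+1}^t$ has diameter at most $C_1(b+\eta)r_i$. It contains $z_t(x)$, so it lies in $G(Z_i,4)$. This proves (B$_{k+1}$).
\end{proof}

\section{Proof of the main proposition}\label{s:proof}

\subsection{Idea of the proof}

By Proposition \ref{prop:avoid}, we only have to understand the orbits that avoid the walls. We first split the vertical bundle over these orbits into dominated lines $L_1,\dots,L_s$, where $L_1$ is the strongest. Then we treat the lines in turn.

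Suppose that $F\oplus L_1\oplus\dots\oplus L_{j-1}$ is already expanded. Open sets then grow to a uniform size in these directions. Where $L_j$ has a negative exponent, they meet a stable manifold, and we remove that region from consideration. On what is left, a small vertical dilation makes $L_j$ expanding. The dilation changes the orbits, and we control this change by letting its scale tend to zero and taking limits of invariant measures.

Fix $\eta$ and $\cU_0$ from Proposition \ref{prop:avoid}. We may assume that $\cU$ is open and contained in $\cU_0$, and that the splitting $E\oplus F$ persists on $\cU$. Choose an affine model $f_0\in\cU$ of small scale $r_0$. The scales chosen below will satisfy
\begin{equation}\label{eq:scales}
r_{i+1}\leq\eta r_i/10.
\end{equation}

\subsection{Splitting the vertical bundle}\label{ss:split}

Let $\Sigma_0$ be the space of sequences $\om=(Q_t)_{t\in\ZZ}$ of cells of $Z_0$ in which each $(Q_t,Q_{t+1})$ is an edge. Let $\sigma$ be the shift, and put $A(\om)=A_{Q_0Q_1}$ and $B(\om)=B_{Q_0Q_1}$. There is a unique point $\xi(\om)\in\RR^u$ whose successive images under $\alpha_{Q_0Q_1},\alpha_{Q_1Q_2},\dots$ stay bounded. It depends continuously on $\om$.

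Choose $\vep_0$ so small that $f_0\circ h\in\cU$ for every $h$ given by Lemma \ref{lem:franks} with $\vep=\vep_0$. Let $N$ be given by Proposition \ref{prop:cocycle} for $s$, $\La$ and $\vep_0$. The set $X$ of values of $\xi$ at sequences of period at most $N$ is finite. Hence
\[Z_1=\{z\in G(Z_0,1):x(z)\in X\}\]
is a vertical wall at some small scale $r_1$. The subshift
\[\Sigma=\{\om\in\Sigma_0: d(\xi(\sigma^t\om),X)\geq\eta r_1\text{ for all }t\}\]
has no periodic point of period at most $N$. Proposition \ref{prop:cocycle} gives a map $S$ on $\Sigma$, with $\|S-I\|\leq\vep_0$, such that $BS$ has a dominated splitting into lines $L_1(\om),\dots,L_s(\om)$. For some $m$, the matrix $S(\om)$ depends only on $Q_{-m},\dots,Q_m$.

Let $H$ be vertical, and let $z$ be a point whose full orbit under $f_0\circ H$ lies in $G(Z_0,4)\cap G(Z_1,4)$. By Lemma \ref{lem:fibered}, its {\em itinerary} $\om$ through the cells of $Z_0$ belongs to $\Sigma_0$, and $x(z)=\xi(\om)$. Since the orbit avoids $Z_1$, we have $\om\in\Sigma$.

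Take a spherical wall $Z_2$ of small scale $r_2$, and a point $z_R$ in each of its cells $R$. If the $f_0$-itinerary of $z_R$ agrees for $|t|\leq m$ with some $\om\in\Sigma$, put $S_R=S(\om)$. Otherwise put $S_R=I$. Let $h_2$ be given by Lemma \ref{lem:franks}, and define
\[g_0=f_0\circ h_2,\qquad G_0=G(Z_0,4)\cap G(Z_1,4)\cap G(Z_2,4).\]
We take $r_2$ so small that, whenever $d_{C^0}(H,\mathrm{id})\leq2r_2$ and $z\in R$, the points $(f_0\circ H)^t(z)$ and $f_0^t(z_R)$ are $\eta r_0$-close for $|t|\leq m$. For a point $z\in R$ as in the previous paragraph, with itinerary $\om$, this gives $S_R=S(\om)$.

The later perturbations will have the form
\[g_j=g_{j-1}\circ h_{j+2},\qquad G_j=G_{j-1}\cap G(Z_{j+2},4),\qquad 1\leq j\leq s,\]
where $Z_{j+2}$ is a spherical wall and $h_{j+2}$ comes from Lemma \ref{lem:franks} with positive {\em scalar} matrices. By \eqref{eq:scales}, the maps $h_{i'}$ with $i'>i$ together move points by less than $\eta r_i$. Hence, at every point $z$ whose full $g_j$-orbit lies in $G_j$,
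\begin{equation}\label{eq:derivative}
Dg_j(z)=\diag\big(A(\om),\;c_j(z)B(\om)S(\om)\big).
\end{equation}
Here $\om\in\Sigma$ is the $g_j$-itinerary of $z$. The locally constant function $c_j:G_j\to(0,\infty)$ is the product of the scalars attached to the cells of $Z_3,\dots,Z_{j+2}$ that contain $z$.

Thus, when $g_j\in\cU$, its maximal invariant set in $G_j$ has a dominated splitting into the horizontal bundle $L_0$ and the lines $L_1,\dots,L_s$, in decreasing order of strength. For $i\geq1$, the exponent of an invariant measure $\mu$ along $L_i$ is
\begin{equation}\label{eq:exponent}
\chi_i(\mu,g_j)=\int\big(\log c_j(z)+\varphi_i(\om(z))\big)\,d\mu(z),
\end{equation}
where $\varphi_i(\om)=\log\|B(\om)S(\om)|_{L_i(\om)}\|$ is continuous on $\Sigma$.

\subsection{The induction on the central lines}

\begin{Proposition}\label{prop:induction}
For $0\leq j\leq s$, there are $g_j$ and $G_j$ as above, an open set $W_j\subset M$, an open neighborhood $\cN_j\subset\cU$ of $g_j$, and a finite union $P_j$ of hyperbolic periodic orbits with a continuation on $\cN_j$, such that:
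\begin{itemize}
\item[(a)] the bundle $L_j$ is uniformly expanded on $K_j=\bigcap_{t\in\ZZ}g_j^t(G_j\setminus W_j)$;
\item[(b)] if $g\in\cN_j$, and the forward $g$-orbit of $z$ eventually stays in $G_j$ and visits $W_j$ infinitely often, then $z\in\Cl(W^s(P_{j,g}))$.
\end{itemize}
\end{Proposition}

For $j=0$, take $W_0$ and $P_0$ empty and $\cN_0=\cU$. Suppose the proposition holds for $j-1$. Over $K_{j-1}$, put
\[F'=L_0\oplus\dots\oplus L_{j-1},\qquad E'=L_j\oplus\dots\oplus L_s.\]
By (a) and domination, $F'$ is uniformly expanded. We are therefore in the setting of Section \ref{ss:discs}, with the map $g_{j-1}$ and the compact set $G_{j-1}\setminus W_{j-1}$. Let $\varrho$ and an open neighborhood $\cN\subset\cN_{j-1}$ be given by Lemma \ref{lem:growth}. Fix $\vep>0$ such that $g_{j-1}\circ h\in\cN$ for every $h$ given by Lemma \ref{lem:franks} with matrices $I$ or $e^\vep I$. This choice does not depend on the scale of $h$.

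\subsubsection{The central exponent is non-negative}

Call an open set {\em guarded} if it is guarded by a disc contained in the stable manifold of an adapted periodic orbit of $g_{j-1}$. Let $W^*$ be the union of all guarded sets.

\begin{Lemma}\label{lem:nonneg}
Every $g_{j-1}$-invariant measure $\mu$ supported in $K_{j-1}\setminus W^*$ has $\chi_j(\mu,g_{j-1})\geq0$. Moreover, there is a finite union $W$ of guarded sets such that $\chi_j(\mu,g_{j-1})>-\vep/2$ for every invariant measure $\mu$ supported in $K_{j-1}\setminus W$.
\end{Lemma}

\begin{proof}
If the first assertion fails, it fails for an ergodic $\mu$. By domination, all exponents of $\mu$ along $E'$ are then negative. Lemmas \ref{lem:closing} and \ref{lem:guard} give a point of $\supp(\mu)$ with a guarded neighborhood, which is a contradiction.

Write $W^*$ as a countable union of guarded sets $V_1,V_2,\dots$. Suppose that each set $K_{j-1}\setminus(V_1\cup\dots\cup V_k)$ supports an invariant measure with exponent at most $-\vep/2$. Then a weak* limit of these measures contradicts the first assertion.
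\end{proof}

Let $P'$ be the union of the finitely many adapted orbits used to guard the sets that form $W$. By Lemma \ref{lem:guard}, each point of $P'$ has a neighborhood guarded by a disc in its own stable manifold. Adding these neighborhoods, we may assume that $W$ contains a compact neighborhood $V'$ of $P'$. Put $W_j=W_{j-1}\cup W$.

\subsubsection{Raising the central exponent}

For small $r$, take a spherical wall $Z^r$ of scale $r$. Apply Lemma \ref{lem:franks} with $S_R=I$ on the cells that meet $V'$, and $S_R=e^\vep I$ on the others. Call the resulting map $h^r$, and put $g^r=g_{j-1}\circ h^r$. Then $g^r\in\cN$, we have $g^r=g_{j-1}$ on $V'$, and $g^r\to g_{j-1}$ uniformly as $r\to0$. Let $K^r$ be the maximal invariant set of $g^r$ in $(G_{j-1}\cap G(Z^r,4))\setminus W_j$.

\begin{Lemma}\label{lem:positive}
For all small $r$, the line $L_j$ is uniformly expanded on $K^r$.
\end{Lemma}

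\begin{proof}
Otherwise there are scales $r\to0$ and $g^r$-invariant measures $\mu_r$ on $K^r$ with $\chi_j(\mu_r,g^r)\leq0$. Lift $\mu_r$ to a measure $\hat\mu_r$ on $M\times\Sigma$ by adjoining the $g^r$-itinerary. For small $r$, the cells that meet $V'$ are contained in $W$, so $K^r$ meets only cells with $S_R=e^\vep I$. By \eqref{eq:exponent},
\begin{equation}\label{eq:limit}
\int\big(\log c_{j-1}(z)+\varphi_j(\om)\big)\,d\hat\mu_r(z,\om)\leq-\vep .
\end{equation}
Let $\hat\mu$ be a weak* limit, and let $\mu$ be its projection to $M$. The measure $\mu$ is $g_{j-1}$-invariant and supported in the compact set $G_{j-1}\setminus W_j$. Hence it is supported in $K_{j-1}\setminus W$.

The sets $Q[4]$ are compact and disjoint, so a limit of $g^r$-itineraries is the $g_{j-1}$-itinerary of the limit point. Thus $\hat\mu$ is the lift of $\mu$. The integrand in \eqref{eq:limit} is continuous on $G_{j-1}\times\Sigma$, and we obtain $\chi_j(\mu,g_{j-1})\leq-\vep$. This contradicts Lemma \ref{lem:nonneg}.
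\end{proof}

\subsubsection{The intersections persist}

\begin{Lemma}\label{lem:persist}
For all small $r$, and all $g$ sufficiently $C^1$ close to $g^r$, the set $W^s(P'_g)$ meets every $F'$-disc of radius $\varrho$ centered in $W$.
\end{Lemma}

\begin{proof}
Let $\Delta$ be one of the finitely many guarding discs. Choose $k$ such that $g_{j-1}^t(\Delta)\subset V'$ for all $t\geq k$. Since $g^r=g_{j-1}$ on $V'$, the set $P'$ consists of hyperbolic periodic orbits of $g^r$, and the map $(g^r)^{-k}\circ g_{j-1}^k$ sends $\Delta$ into their stable manifolds for $g^r$. This map converges uniformly to the inclusion as $r\to0$.

Compact parts of stable manifolds vary continuously with the diffeomorphism. So, for small $r$ and $g$ close to $g^r$, the set $W^s(P'_g)$ contains the image of a map $\Delta\to M$ as close to the inclusion as we wish. The definition of guarding gives the conclusion.
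\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:induction}]
Choose $r_{j+2}=r$ satisfying \eqref{eq:scales} and the last two lemmas. Put $Z_{j+2}=Z^r$ and $g_j=g^r$. Let $\cN_j\subset\cN$ be an open neighborhood of $g_j$ on which Lemma \ref{lem:persist} holds. Let $P_j$ be the union of $P'$ and the continuation of $P_{j-1}$. Property (a) is Lemma \ref{lem:positive}.

Let $g$ and $z$ be as in (b). If the orbit of $z$ visits $W_{j-1}$ infinitely often, the induction hypothesis applies. Otherwise the orbit eventually stays in $G_{j-1}\setminus W_{j-1}$ and visits $W$ infinitely often. By Lemma \ref{lem:growth}, every neighborhood $U$ of $z$ then has an iterate containing an $F'$-disc of radius $\varrho$ centered in $W$. By Lemma \ref{lem:persist}, $U$ meets $W^s(P'_g)$.
\end{proof}

\subsection{Finishing the proof}

On $K_s$ the weakest line is uniformly expanded, and therefore so is the whole tangent bundle. Thus $K_s$ is a finite, possibly empty, union of repelling periodic orbits. Put $P=P_s\cup K_s$. By Lemma \ref{lem:fibered} and upper semi-continuity of maximal invariant sets, $g_s$ has an open neighborhood $\cV\subset\cN_s$ such that every $g\in\cV$ has two properties:
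\begin{itemize}
\item $g$ is $\eta r_{s+2}$-fibered;
\item the maximal invariant set of $g$ in $G_s\setminus W_s$ is contained in the continuation of $K_s$.
\end{itemize}

Let $g\in\cV$. By Proposition \ref{prop:avoid}, the points $z$ whose orbit eventually stays in $G_s$ are dense in $M$. If such an orbit visits $W_s$ infinitely often, then $z\in\Cl(W^s(P_g))$ by Proposition \ref{prop:induction}. Otherwise its $\om$-limit set consists of repelling periodic points of $P_g$, which forces $z\in P_g$. Hence $W^s(P_g)$ is dense in $M$, and Proposition \ref{prop:main} is proved. \qed

\end{document}
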